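\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{Sum Complexes and the Number of Homotopy Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h(n)$ be the number of homotopy types of simplicial complexes on $n$ vertices. Newman proved that $\log_2h(n)\ge 2^{0.02n}$ for large $n$. We show that
$\log_2 h(n)=(1+o(1))\binom{n}{\lfloor n/2\rfloor}$.
Thus, on a logarithmic scale, there are as many homotopy types as there are complexes. The proof rests on a rigidity property of the sum complexes of Linial, Meshulam and Rosenthal, which lets a bounded number of Steenrod squares recognize exponentially many individual faces.
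\end{abstract}

\section{Introduction}

How many different spaces can be built on $n$ vertices? Let $h(n)$ denote the number of homotopy types of simplicial complexes on $n$ vertices. The problem of estimating $h(n)$ was raised by Nanda, and Kalai conjectured that the growth is doubly exponential (see \cite{newman}). Counting the complexes themselves is Dedekind's problem, and Kleitman \cite{kleitman} showed that their number is $2^{(1+o(1))\binom{n}{\lfloor n/2\rfloor}}$. Newman \cite{newman} confirmed Kalai's conjecture by proving that $\log_2h(n)\ge2^{0.02n}$ for large $n$. To our knowledge this has not been improved (see also \cite{gmmp}). He distinguished complexes by the torsion in their homology, and left open whether $0.02$ can be replaced by $1-o(1)$. We determine $\log_2 h(n)$ asymptotically.

\begin{theorem}\label{main}
$$\log_2h(n)=(1+o(1))\binom{n}{\lfloor n/2\rfloor}.$$
Moreover, there are $2^{(1-o(1))\binom{n}{\lfloor n/2\rfloor}}$ complexes on $n$ vertices whose mod $2$ cohomologies are pairwise non-isomorphic as graded modules over the Steenrod algebra.
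\end{theorem}

We need some notation. All coefficients are in $\F$. For a finite set $W\neq\emptyset$, let $C_j(W)$ be the vector space whose basis consists of the $j$-element subsets of $W$. Note that these spaces are indexed by cardinality, whereas cohomology groups will have their usual grading. The boundary operator is $\partial\sigma=\sum_{x\in\sigma}(\sigma\setminus x)$, and its kernel on $C_j(W)$ is $Z_j(W)=\partial C_{j+1}(W)$. For a family $\cA$ of $j$-sets, $\spn{\cA}$ denotes the span of their boundaries. The family is \emph{independent} if these boundaries are linearly independent. It is a \emph{$j$-tree} on $W$ if they form a basis of $Z_{j-1}(W)$. Thus a $j$-tree is the set of facets of a $(j-1)$-dimensional hypertree in the sense of Kalai \cite{kalai}, taken over $\F$. It has $\binom{|W|-1}{j-1}$ members, and is empty unless $1\le j\le|W|$. The simplest $j$-tree is the \emph{cone} with apex $z$, which consists of all $j$-sets containing $z$.

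Our main tool is another family of trees. Let $1\le s<p$ be integers, where $p$ need not be prime. For $S\subset\Z_p$ write $\Sigma S=\sum_{x\in S}x$, and let
$$X_a=\{S\subset\Z_p:|S|=s,\ \Sigma S=a\},\qquad X_A=\bigcup_{a\in A}X_a .$$
These are the facets of the \emph{sum complexes} of Linial, Meshulam and Rosenthal \cite{lmr}. Using the Fourier transform, they showed that $X_A$ is acyclic when $A$ is an interval of length $s$, provided that $s$ is coprime to $p$ and the characteristic does not divide $p$. We use this phenomenon for $p=2s$ in characteristic $2$. In that case six subspaces suffice to pin down every face of $X_a$.

\begin{theorem}\label{rigid}
Let $p=2s\ge4$ and $a\in\Z_p$. Let $\varphi$ be a linear automorphism of $Z_{s-1}(\Z_p)$ that preserves $\spn{\cA}$ for each of the six families
$$\{S\in X_b:0\in S\},\quad\{S\in X_b:0\notin S\},\quad X_{[b+1,\,b+s-1]}\qquad(b=a,\ a+s).$$
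Then $\varphi(\partial S)=\partial S$ for every $S\in X_a$.
\end{theorem}

\noindent{\bf Example:} For $p=4$ we have $X_0=\{13\}$, $X_1=\{01,23\}$, $X_2=\{02\}$ and $X_3=\{03,12\}$. Any two consecutive classes form a spanning path. The classes $X_0,X_1,X_2$ form a $4$-cycle, so modulo $\spn{X_1}$ the edge $13$ has the same boundary as its rotation $02$. In general it is this rotation that $\varphi$ is forced to respect.

\medskip
Let $K$ be a $j$-tree. For $\gamma\in Z_{j-1}(W)$ let $f_K(\gamma)$ be the unique chain supported on $K$ with boundary $\gamma$. For $j$-sets $\sigma,\tau$, let $M_K(\sigma,\tau)$ be the coefficient of $\tau$ in $f_K(\partial\sigma)$. When $j$ is close to $n/2$ there are enough trees for Theorem \ref{main}, but all of them are acyclic. We therefore remove a few faces from $K$ and attach a fixed complex whose Steenrod squares mark the subspaces of Theorem \ref{rigid}. The homotopy type of the result $\Gamma_K$ remembers a certain submatrix of $M_K$. We then show, again by sorting faces according to their sums, that this submatrix takes sufficiently many values.

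Two general ideas behind this plan are classical. A few subspaces can make a large vector space rigid \cite{brenner}, and matrix problems can be encoded in stable homotopy types \cite{drozd}. The difficulty here is to do so without spending any vertices, since the loss of a single vertex halves the bound in Theorem \ref{main}.

Theorem \ref{rigid} is proved in Section \ref{s:sum}. The complexes $\Gamma_K$ are studied in Section \ref{s:coh}, and the submatrices of $M_K$ in Section \ref{s:read}. Section \ref{s:proof} contains the proof of Theorem \ref{main}, and Section \ref{s:rem} lists some remaining questions.

\section{Rigidity of Sum Complexes}\label{s:sum}

Let $R(S)=\{x+1:x\in S\}$. This rotation maps $X_a$ bijectively onto $X_{a+s}$.

\begin{claim}\label{interval}
Let $1\le s<p$ and $a\in\Z_p$.

(i) If $S\in X_a$ then $\partial S+\partial R(S)\in\spn{X_{[a+1,\,a+s-1]}}$.

(ii) $X_{[a+1,\,a+s]}$ is an $s$-tree on $\Z_p$.
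\end{claim}

\begin{proof}
Identify $\bigoplus_jC_j(\Z_p)$ with the algebra $\F[v_x:x\in\Z_p]/(v_x^2:x\in\Z_p)$. Then $\partial$ is the derivation with $\partial v_x=1$, so
\begin{equation}\label{cross}
\prod_{x\in S}(v_x+v_{x+1})
\end{equation}
is a cycle. Choosing the second summand in exactly $i$ of the factors gives either zero or a member of $X_{a+i}$. For $i=0$ we get $S$, and for $i=s$ we get $R(S)$. This proves (i).

By (i), $\spn{X_{[a,\,a+s-1]}}\subset\spn{X_{[a+1,\,a+s]}}$ for all $a$. Going around $\Z_p$, we see that these spaces coincide, so they all equal $Z_{s-1}(\Z_p)$. Hence $|X_{[a+1,\,a+s]}|\ge\binom{p-1}{s-1}$. The average of the left-hand side over $a$ is $\frac sp\binom ps=\binom{p-1}{s-1}$. Equality therefore holds for every $a$, and (ii) follows.
\end{proof}

The Fourier argument of \cite{lmr} splits the boundary operator into Vandermonde blocks. The cycle (\ref{cross}) is the linear relation among $s+1$ consecutive rows of such a block, written in terms of faces. In this form it needs no roots of unity.

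\begin{proof}[Proof of Theorem \ref{rigid}]
For $b\in\{a,a+s\}$ let $N_b\subset C_s(\Z_p)$ be the span of $X_b$. Since $2s=0$ in $\Z_p$, the rotation $R$ interchanges $N_a$ and $N_{a+s}$. By Claim \ref{interval}(ii), $\partial$ is injective on $N_b$. As $\varphi$ preserves $\spn{X_b}$, there is a unique automorphism $\tilde\varphi$ of $N_a\oplus N_{a+s}$ that preserves both summands and satisfies $\partial\tilde\varphi=\varphi\partial$. Let $\pi_x$ be the coordinate projection of $N_a\oplus N_{a+s}$ onto the span of the faces that contain $x$. By assumption $\tilde\varphi$ commutes with $\pi_0$.

Let $u\in N_b$. By Claim \ref{interval}(i), both $\varphi(\partial u+\partial Ru)$ and $\partial\tilde\varphi u+\partial R\tilde\varphi u$ lie in $\spn{X_{[b+1,\,b+s-1]}}$. So does their sum $\partial(\tilde\varphi Ru+R\tilde\varphi u)$. But $\tilde\varphi Ru+R\tilde\varphi u\in N_{b+s}$, and $X_{[b+1,\,b+s]}$ is independent. Hence $\tilde\varphi R=R\tilde\varphi$.

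It follows that $\tilde\varphi$ commutes with every $\pi_x=R^x\pi_0R^{-x}$, and thus with $\prod_{x\in S}\pi_x$, which is the projection onto the single face $S$. So $\tilde\varphi$ is an invertible diagonal matrix over $\F$, that is, the identity.
\end{proof}

\section{Cohomology of $\Gamma_K$}\label{s:coh}

In this section we turn a submatrix of $M_K$ into a homotopy invariant.

\begin{proposition}\label{top}
For every $c\ge1$ there exist a finite set $U$, whose size can be given either parity, a point $z\in U$, an integer $k$, and a $k$-tree $D\cup\{G\}$ on $U$ with $G\notin D$, such that the following holds.

Let $s\ge\max(c,2)$, $p=2s$ and $r=s+k$. Let $a\in\Z_p$ and $P\subset X_{[a,\,a+c-1]}$, and partition $\{G\cup S:S\in P\}$ into two families $\In$ and $\Out$. Let $E$ be the family of all $r$-sets $F\cup S$, with $F\subset U$ and $S\subset\Z_p$, such that
\begin{equation}\label{defE}
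(S\notin P\text{ and }z\in F)\quad\text{or}\quad(S\in P\text{ and }F\in D).
\end{equation}
Let $T$ be any finite set. Then to every $r$-tree $K$ on $T\sqcup U\sqcup\Z_p$ that contains $E\cup\Out$ and is disjoint from $\In$, one can assign a complex $\Gamma_K$ on $T\sqcup U\sqcup\Z_p$ with the following property. If $H^*(\Gamma_K)\cong H^*(\Gamma_{K'})$ as graded modules over the Steenrod algebra, then $M_K$ and $M_{K'}$ agree on $\In\times\Out$.
\end{proposition}

We first describe the construction. The topological facts that we use can be found in \cite[Sections 2.C and 4.L]{hatcher}.

Let $\ell=6c$, let $t_i=2^{i+1}$ for $1\le i\le\ell$, and let $k=t_\ell$. Let $Y_0$ be a $k$-sphere. For $1\le i\le\ell$ let $Y_i$ be the $(k-t_i)$-fold reduced suspension of $\RP^{2t_i}/\RP^{t_i-1}$. It is obtained from $Y_0$ by attaching cells of dimension greater than $k$, and $H^k(Y_i)\to H^k(Y_0)$ is an isomorphism. In $H^*(\RP^\infty)=\F[x]$ the total square of $x^{t_i}$ is $x^{t_i}+x^{2t_i}$. Hence, for $t>0$, the operation $\Sq^t$ is nonzero on $H^k(Y_i)$ iff $t=t_i$.

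Let $Y_*$ be obtained from $S^{k-2}\vee Y_0$ by attaching a $(k+2)$-cell along the sum of the suspended Hopf maps $\nu\in\pi_{k+1}(S^{k-2})$ and $\eta\in\pi_{k+1}(Y_0)$. Its reduced cohomology is $\F$ in degrees $k-2,k,k+2$ and is zero elsewhere. Both
\begin{equation}\label{hopf}
\Sq^4:H^{k-2}(Y_*)\to H^{k+2}(Y_*)\quad\text{and}\quad\Sq^2:H^k(Y_*)\to H^{k+2}(Y_*)
\end{equation}
are isomorphisms.

Let $Y$ be the union of $Y_1,\ldots,Y_\ell,Y_*$ along $Y_0$. By attaching the cells one at a time as simplicial mapping cones, we may assume that $Y$ is a finite simplicial complex, that all the above spaces are subcomplexes, and that $S^{k-2}$ is the boundary of a $k$-set $G$. Let $U$ consist of the vertices of $Y$, a new vertex $z$, and one further vertex if the parity requires it. Let $\widehat Y$ be the union of $Y$ and the cone over $Y_0$ with apex $z$. The cycle $\partial G$ is not a boundary in $\widehat Y\simeq Y/Y_0$. Take a maximal independent family of $k$-sets of $\widehat Y$, add $G$, and extend to a $k$-tree $D\cup\{G\}$ on $U$. Then
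\begin{equation}\label{spanD}
\partial F\in\spn D\quad\text{for every $k$-set }F\in\widehat Y .
\end{equation}

Now let $\cA_1,\ldots,\cA_\ell$ be the families that Theorem \ref{rigid} associates with the $c$ residues $a,\ldots,a+c-1$. For an $s$-set $S\subset\Z_p$, let $Y_S$ be the union of $Y_0$, of all $Y_i$ with $S\in\cA_i$, and of $Y_*$ if $S\in P$. Let $\Gamma$ be the complex of all sets $F\cup S$, with $F\subset U$ and $S\subset\Z_p$, such that
$$|S|<s,\quad\text{or}\quad|S|=s\text{ and }F\in Y_S,\quad\text{or}\quad|S|=s+1\text{ and }F\in Y_0 .$$
Finally let
$$\Gamma_K=\Gamma\cup\{\sigma\subset T\sqcup U\sqcup\Z_p:|\sigma|<r\}\cup(K\setminus\Out).$$

An $(r-2)$-cochain of $\Gamma_K$ is an arbitrary function $\alpha$ on the $(r-1)$-sets. Let $\Omega_K\subset\F^P$ be the space of all vectors $\bigl(\alpha(\partial(G\cup S))\bigr)_{S\in P}$, where $\alpha$ is an $(r-2)$-cocycle of $\Gamma_K$.

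\begin{claim}\label{graph}
Under the identification $\F^P=\F^{\Out}\oplus\F^{\In}$, the space $\Omega_K$ is the graph of the linear map with matrix $(M_K(\sigma,\tau))_{\sigma\in\In,\,\tau\in\Out}$.
\end{claim}

\begin{proof}
For an $r$-set $\sigma$ write $\beta(\sigma)=\alpha(\partial\sigma)$. We first show that if $\beta$ vanishes on $E$, then it vanishes on all $r$-sets of $\Gamma$. Let $F\cup S$ be an $r$-set with $F\subset U\setminus z$, $S\subset\Z_p$ and $S\notin P$. The sum of $\beta$ over the facets of $F\cup z\cup S$ is zero. The facets obtained by deleting a point of $F$ are in $E$, so
\begin{equation}\label{beta}
\beta(F\cup S)=\sum_{x\in S}\beta\bigl(F\cup z\cup(S\setminus x)\bigr).
\end{equation}
If $|S|\le s$, all sets on the right are in $E$. Thus $\beta$ vanishes on every $r$-set $F\cup S\subset U\cup\Z_p$ with $|S|\le s$ and $S\notin P$.

Consequently, for $S\in P$ the function $F\mapsto\beta(F\cup S)$ on $k$-subsets of $U$ vanishes on $\partial C_{k+1}(U)=Z_k(U)$. It also vanishes on $D$, and hence by (\ref{spanD}) on all $k$-sets of $\widehat Y$. It remains to consider $|S|=s+1$ and $F\in Y_0$. Here $F\cup z\in\widehat Y$, so every term on the right of (\ref{beta}) is zero.

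Since $E\subset K\setminus\Out$, it follows that $\alpha$ is a cocycle of $\Gamma_K$ iff $\beta$ vanishes on $K\setminus\Out$. As $K$ is a tree, the values of $\beta$ on $\Out$ can be prescribed freely, and then $\beta(\sigma)=\sum_{\tau\in\Out}M_K(\sigma,\tau)\beta(\tau)$ for all $\sigma$.
\end{proof}

\begin{claim}\label{squares}
$H^r(\Gamma_K)$ can be identified with the dual of $Z_{s-1}(\Z_p)$ in such a way that for all $y\in H^r(\Gamma_K)$:

(i) $\Sq^{t_i}y=0$ iff $y$ vanishes on $\spn{\cA_i}$.

(ii) $\Sq^2y\in\Sq^4H^{r-2}(\Gamma_K)$ iff $(y(\partial S))_{S\in P}\in\Omega_K$.
\end{claim}

\begin{proof}
Let $\Gamma^-\subset\Gamma^0\subset\Gamma$ be the subcomplexes given by $|S|<s$ and $|S|\le s$. The complex $\Gamma^-$ is a cone. The quotient $\Gamma^0/\Gamma^-$ is the wedge, over all $s$-sets $S$, of the spaces $(S*Y_S)/(\partial S*Y_S)$, and such a space is homotopy equivalent to the $s$-fold suspension of $Y_S$. We obtain isomorphisms
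\begin{equation}\label{wedge}
\widetilde H^{d+s}(\Gamma^0)\cong\bigoplus_{|S|=s}\widetilde H^d(Y_S)
\end{equation}
that commute with the Steenrod squares. By Mayer--Vietoris, $H^k(Y_S)\cong H^k(Y_0)=\F$, and for $d\ne k$ the group $\widetilde H^d(Y_S)$ is the direct sum of the corresponding groups of the pieces $Y_i,Y_*$ that make up $Y_S$. In particular $H^r(\Gamma^0)$ is the space of all functions on the $s$-subsets of $\Z_p$.

The cochain complex of $(\Gamma,\Gamma^0)$ is a direct sum of copies of the reduced cochain complex of $Y_0$, shifted by $s+1$, one for each $(s+1)$-set. So $H^*(\Gamma,\Gamma^0)$ is concentrated in degree $r+1$, where it is the space of functions on $(s+1)$-sets. The connecting map sends a function $y$ on $s$-sets to the function $S'\mapsto\sum_{x\in S'}y(S'\setminus x)$. Hence $H^r(\Gamma)$ is the dual of $C_s(\Z_p)/\partial C_{s+1}(\Z_p)$, which $\partial$ identifies with $Z_{s-1}(\Z_p)$. Moreover, $H^d(\Gamma)\to H^d(\Gamma^0)$ is injective for $d\ge r+2$.

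The faces of $\Gamma_K$ outside $\Gamma$ have dimension at most $r-1$, so $H^d(\Gamma_K)\cong H^d(\Gamma)$ for $d\ge r$. This gives the required identification. It also shows that an equation in $H^d(\Gamma_K)$ with $d\ge r+2$ may be checked in (\ref{wedge}).

The $S$-component of $y$ in (\ref{wedge}) is $y(\partial S)$ times the generator of $H^k(Y_S)$. Since $t_i\ge4$, the operation $\Sq^{t_i}$ is nonzero on this generator iff $S\in\cA_i$. This proves (i).

Let $\alpha$ be an $(r-2)$-cocycle of $\Gamma_K$. If $S\notin P$, the $S$-components of $\Sq^2y$ and of $\Sq^4[\alpha]$ both vanish. If $S\in P$, then $\partial(G\cup S)$ is a cycle of $\Gamma^0$, and modulo $\Gamma^-$ it is the join of $S$ with the generator $\partial G$ of $H_{k-2}(Y_S)$. So the $S$-component of $[\alpha]$ is $\alpha(\partial(G\cup S))$ times the generator of $H^{k-2}(Y_S)$. By (\ref{hopf}), $\Sq^2y=\Sq^4[\alpha]$ iff $y(\partial S)=\alpha(\partial(G\cup S))$ for all $S\in P$. This proves (ii).
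\end{proof}

\begin{proof}[Proof of Proposition \ref{top}]
Let $\Phi:H^*(\Gamma_K)\to H^*(\Gamma_{K'})$ be an isomorphism. By Claim \ref{squares}(i), its transpose in degree $r$ is an automorphism of $Z_{s-1}(\Z_p)$ that preserves every $\spn{\cA_i}$. By Theorem \ref{rigid}, $(\Phi y)(\partial S)=y(\partial S)$ for all $y$ and all $S\in P$. The family $P$ is independent by Claim \ref{interval}(ii), so every vector in $\F^P$ has the form $(y(\partial S))_{S\in P}$. Claim \ref{squares}(ii) now gives $\Omega_K=\Omega_{K'}$, and Claim \ref{graph} completes the proof.
\end{proof}

\section{How Much Does a Submatrix of $M_K$ Reveal?}\label{s:read}

Let $J(m)=\{j\in\Z:|j-m/2|\le m^{2/3}\}$. We will repeatedly use two elementary facts. First, $2^{-m}\sum_{j\in J(m)}\binom mj\to1$ as $m\to\infty$. Second, for fixed $m$ and $i$,
\begin{equation}\label{ratio}
\binom{w-m}{j-i}\Big/\binom wj\to2^{-m}\qquad\text{as $w\to\infty$ and $j/w\to\tfrac12$.}
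\end{equation}

\subsection{The number of trees}

The following claim is proved by the method of Kudekar et al.\ \cite{kkmpsu} for symmetric codes on the erasure channel, in the version for large orbits \cite{kcp}. We need Talagrand's inequality \cite{talagrand}. Suppose that an increasing event has probability $\theta(\rho)$ under the product measure with parameter $\rho\in(0,1)$, and let $\iota(\rho)$ be the largest probability that a given coordinate is pivotal. Then $\theta'\ge c_0\,\theta(1-\theta)\log(1/\iota)$, where $c_0>0$ is an absolute constant.

\begin{claim}\label{trees}
Let $\epsilon>0$. If $m$ is odd and sufficiently large and $j\in J(m)$, then there are at least $2^{(1-\epsilon)\binom mj}$ $j$-trees on $m$ points.
\end{claim}

\begin{proof}
Let $Q=\binom mj$, and let $\cA$ contain each $j$-set independently with probability $\rho$. Let $g(\rho)$ be the expectation of $\dim\spn\cA$, and let $\theta(\rho)$ be the probability that $\partial\sigma\in\spn{\cA\setminus\{\sigma\}}$. The latter does not depend on the $j$-set $\sigma$. Then $g'=Q(1-\theta)$, $g(0)=0$ and $g(1)=jQ/m$, so
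\begin{equation}\label{area}
\int_0^1\theta=1-j/m=\tfrac12+o(1).
\end{equation}

The orbits of the stabilizer of $\sigma$ on the other $j$-sets have sizes $\binom ji\binom{m-j}i$, where $1\le i\le\min(j,m-j)$. As $j\ne m-j$, each of these is at least $m/2$. By Russo's formula $\theta'$ is the sum of the pivotal probabilities, so $\iota\le2\theta'/m$. Considering separately the cases $\theta'\le\sqrt m$ and $\theta'>\sqrt m$, we get $\theta'\ge c_1\theta(1-\theta)\log m$ for large $m$, with an absolute constant $c_1>0$.

Fix a small $\delta>0$. If $\theta(\frac12-\delta)\ge\delta$, then the last inequality gives $\theta(\frac12-\frac\delta2)=1-o(1)$, contrary to (\ref{area}). Hence $\theta<\delta$ on $[0,\frac12-\delta]$ for large $m$, and $g(\frac12)\ge(\frac12-2\delta)Q$.

A family $\cA$ can be turned into a tree by deleting $|\cA|-\dim\spn\cA$ sets and adding $jQ/m-\dim\spn\cA$ sets. For $\rho=\frac12$ the expected number of changes is at most $5\delta Q$. So at least half of all $2^Q$ families are within Hamming distance $10\delta Q$ of a tree. For small enough $\delta$, a Hamming ball of this radius has at most $2^{\epsilon Q-1}$ elements.
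\end{proof}

\subsection{Probes and terminals}

Let $W\ne\emptyset$ and $V$ be disjoint sets. For a family $K$ of $r$-subsets of $W\cup V$ and $S\subset V$, the \emph{fiber} of $K$ over $S$ is $K_S=\{F\subset W:F\cup S\in K\}$. The fibers $\zeta_S$ of a chain $\zeta$ are defined in the same way. Thus $\zeta$ is a cycle iff
\begin{equation}\label{fiber}
\partial\zeta_S=\sum_{x\in V\setminus S}\zeta_{S\cup x}\qquad\text{for all }S\subset V.
\end{equation}

A \emph{$j$-probe} on $W$ is a pair $(\gamma,\psi)$, where $\gamma\in Z_{j-1}(W)$ and $\psi$ is a linear functional on $C_j(W)$. Its \emph{value} on a $j$-tree $K$ is $\psi(f_K(\gamma))$. We regard a pair $(\sigma,\tau)$ of $j$-sets as the probe $(\partial\sigma,\tau^*)$, where $\tau^*$ takes the coefficient of $\tau$. Its value is $M_K(\sigma,\tau)$. For a nonempty family $\cK$ of $j$-trees and a set $\Pi$ of $j$-probes, each $K\in\cK$ has a vector of values in $\F^\Pi$. Let $I(\cK,\Pi)$ be the binary logarithm of the number of distinct vectors so obtained. Clearly $I(\cK,\Pi)\le|\Pi|$.

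A \emph{terminal} is a pair $(L,e)$, where for some $i$, $L$ is an $i$-tree on $W$ and $e$ is an $i$-subset of $W$. Given a $j$-probe $(\gamma,\psi)$, we say that the terminal is
\begin{itemize}
\item a \emph{source} for $\gamma$ if $i=j-1$, $e\notin L$ and $e+f_L(\partial e)=\gamma$;
\item a \emph{sink} for $\psi$ if $i=j+1$, $e\in L$ and $e^*(f_L(\zeta))=\psi(\zeta)$ for all $\zeta\in Z_j(W)$.
\end{itemize}

\begin{claim}\label{product}
Suppose that $K_S$ is an $(r-|S|)$-tree on $W$ for every $S\subset V$.

(i) $K$ is an $r$-tree on $W\cup V$.

(ii) Let $(\gamma,\psi)$ be a $j$-probe. Let $S_1,S_2\subset V$ be $(r-j)$-sets with $|S_1\setminus S_2|=1$, and let $S^+=S_1\cup S_2$ and $S^-=S_1\cap S_2$. If $(K_{S^+},e)$ is a source for $\gamma$ and $(K_{S^-},e')$ is a sink for $\psi$, then
$$M_K(e\cup S^+,\,e'\cup S^-)=\psi(f_{K_{S_1}}(\gamma))+\psi(f_{K_{S_2}}(\gamma)).$$
\end{claim}

\begin{proof}
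(i) Suppose that $\zeta\ne0$ is a cycle supported on $K$, and take a maximal $S$ with $\zeta_S\ne0$. By (\ref{fiber}), $\zeta_S$ is a cycle supported on $K_S$, which is impossible. So $K$ is independent. Its size is $\sum_S\binom{|W|-1}{r-|S|-1}=\binom{|W|+|V|-1}{r-1}$.

(ii) Let $\sigma=e\cup S^+$ and apply (\ref{fiber}) to the cycle $\zeta=\sigma+f_K(\partial\sigma)$. By downward induction, $\zeta_S=0$ unless $S\subset S^+$. It then follows in turn that $\zeta_{S^+}=\gamma$, that $\zeta_{S_u}=f_{K_{S_u}}(\gamma)$ for $u=1,2$, and that $\zeta_{S^-}=f_{K_{S^-}}(\zeta_{S_1}+\zeta_{S_2})$. Now take the coefficient of $e'$.
\end{proof}

\subsection{Placing terminals along sum classes}

A set has at most one extension by a point, and at most one deletion of a point, with a prescribed sum (cf.\ \cite{gs,lmr}). For sets of size about $p/2$, each of these exists about half of the time. A bounded number of sum classes, though very sparse, is therefore adjacent to most fibers, and Claim \ref{product}(ii) can be used to read them.

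Fix the following data:
\begin{itemize}
\item a set $W$, a point $z\in W$, an integer $q\ge1$ and a finite set $J$ of integers;
\item for each $j\in J$, a nonempty family $\cK_j$ of $j$-trees and a set $\Pi_j$ of $j$-probes on $W$;
\item a list of terminals $(L_i,e_i)$, $1\le i\le t$, with repetitions allowed, that contains $q$ sources for $\gamma$ and $q$ sinks for $\psi$ whenever $j\in J$ and $(\gamma,\psi)\in\Pi_j$;
\item distinct integers $b_1,\ldots,b_t$.
\end{itemize}
Let $p$ be large and let $V\subset\Z_p$ be disjoint from $W$, with $|V|\ge p-|W|$. Let $|r-p/2|\le p^{3/4}$, and put $n_j=\binom{|V|}{r-j}$.

Given $a\in\Z_p$, we call $S\subset V$ \emph{reserved for $i$} if $|S|+|e_i|=r$ and $\Sigma S+b_i=a$. A set is reserved for at most one $i$. In that case $e_i\cup S$ is called a \emph{port}. It belongs to $\In$ if $e_i\notin L_i$, and to $\Out$ otherwise. Let $\cK(a)$ consist of all $K$ whose fibers are as follows. If $S$ is reserved for $i$, then $K_S=L_i$. If $S$ is unreserved and $j=r-|S|\in J$, then $K_S$ is any member of $\cK_j$. All other fibers are cones with apex $z$. Every $K\in\cK(a)$ is an $r$-tree that contains $\Out$ and is disjoint from $\In$.

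\begin{proposition}\label{read}
If $p$ is sufficiently large in terms of the fixed data, then there are $a\in\Z_p$ and $\Pi\subset\In\times\Out$ such that the number of ports is at most $\frac{5t}p\binom{|W|+|V|}r$, and
$$|\Pi|\le\sum_{j\in J}n_j|\Pi_j|,\qquad I(\cK(a),\Pi)\ge\sum_{j\in J}n_j\Bigl(I(\cK_j,\Pi_j)-\frac4q|\Pi_j|\Bigr).$$
\end{proposition}

\begin{proof}
For each probe $\pi\in\Pi_j$ fix $q$ sources and $q$ sinks in the list. Define a graph $H_\pi$ on the $(r-j)$-subsets of $V$ by joining $S_1$ and $S_2$ if $S_1\cup S_2$ is reserved for one of these sources and $S_1\cap S_2$ is reserved for one of these sinks. The degree of $S$ is $d^+(S)d^-(S)$. Here $d^+(S)$ counts the chosen sources $i$ with $a-\Sigma S-b_i\in V\setminus S$, and $d^-(S)$ counts the chosen sinks $i$ with $b_i-(a-\Sigma S)\in S$. The number $\kappa_\pi$ of components of $H_\pi$ satisfies
$$\kappa_\pi\le\sum_S\frac1{1+d^+(S)d^-(S)} .$$

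Choose $a$ and $S$ uniformly and independently. Then $a-\Sigma S$ is uniform and independent of $S$. Hence, as $p\to\infty$, the distribution of each of $d^+(S)$ and $d^-(S)$ tends to the binomial distribution with parameters $q$ and $\frac12$. Therefore
$$\frac{\mathbb E\,\kappa_\pi}{n_j}\le\Pr[d^-=0]+\mathbb E\,\frac1{1+d^+}\le2^{-q}+\frac2{q+1}+o(1).$$
The number $\lambda_j$ of reserved $(r-j)$-sets has expectation at most $tn_j/p$. So for large $p$ the quantity
$$\kappa=\sum_{j\in J}\sum_{\pi\in\Pi_j}(\kappa_\pi+\lambda_j)$$
has expectation at most $\frac3q\sum_jn_j|\Pi_j|$. The expected number of ports is at most $\frac tp\binom{|W|+|V|}r$. By Markov's inequality, and since $\frac34+\frac15<1$, there is an $a$ for which $\kappa\le\frac4q\sum_jn_j|\Pi_j|$ and the number of ports is as required.

Choose a spanning forest in each $H_\pi$. By Claim \ref{product}(ii), each of its edges $S_1S_2$ gives a pair in $\In\times\Out$ whose value on $K\in\cK(a)$ is the sum of the values of $\pi$ on $K_{S_1}$ and $K_{S_2}$. Let $\Pi$ consist of all these pairs. The bound on $|\Pi|$ is clear.

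The values of $\Pi$ on $K$, together with one bit for each component of each $H_\pi$, determine the value of every $\pi\in\Pi_j$ on every fiber $K_S$ with $|S|=r-j$. The unreserved fibers can be chosen independently of each other. Hence
$$I(\cK(a),\Pi)+\sum_{j}\sum_{\pi\in\Pi_j}\kappa_\pi\ge\sum_j(n_j-\lambda_j)I(\cK_j,\Pi_j).$$
Since $I(\cK_j,\Pi_j)\le|\Pi_j|$, we get $I(\cK(a),\Pi)\ge\sum_jn_jI(\cK_j,\Pi_j)-\kappa$.
\end{proof}

We will apply this proposition twice. The first application shows that a vanishing fraction of the rows and columns of $M_K$ can carry almost the maximal amount of information.

\begin{corollary}\label{sparse}
For every $0<\epsilon<\frac15$ there are a finite set $T$ and a constant $C$ with the following property. Let $W\supset T$ have sufficiently large size $w$, let $z\in W\setminus T$, and let $j\in J(w)$. Then there are a family $\cK_j$ of $j$-trees on $W$ and a set $\Pi_j$ of pairs of $j$-sets such that:

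(a) Each tree in $\cK_j$ contains every $j$-set that contains $z$ and misses $T$.

(b) $|\Pi_j|\le\binom wj$ and $I(\cK_j,\Pi_j)\ge(1-3\epsilon)\binom wj$.

(c) At most $\frac Cw\binom wj$ sets occur in the pairs of $\Pi_j$, and each of them has at least two points in $T$.
\end{corollary}

\begin{proof}
Choose an odd $m$ so large that Claim \ref{trees} holds, $J(m)\subset[4,m-1]$, and $2^{-m}\sum_{i\in J(m)}\binom mi>1-\epsilon$. Let $|T|=m-1$ and $W_0=T\cup z$. For $i\in J(m)$, let $\cK^0_i$ be the family of all $i$-trees on $W_0$, and let $\Pi_i^0$ consist of the pairs $(\sigma,\sigma)$ for all $i$-sets $\sigma\subset W_0$. Since $M_K(\sigma,\sigma)=1$ iff $\sigma\in K$, we have $I(\cK_i^0,\Pi_i^0)\ge(1-\epsilon)\binom mi$.

To get a source for $\partial\sigma$, take a facet $e$ of $\sigma$ and a tree $L$ that contains all its other facets. To get a sink for $\sigma^*$, take $x\in W_0\setminus\sigma$, let $L$ be the cone with apex $x$, and let $e=\sigma\cup x$. List each of these terminals $q=\lceil4/\epsilon\rceil$ times, and attach arbitrary distinct integers to the entries of the list.

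Identify $V=W\setminus W_0$ with $\Z_{w-m}$, and apply Proposition \ref{read} to these data with $r=j$. Let $\cK_j$ and $\Pi_j$ be the resulting family and set of pairs. By (\ref{ratio}), for large $w$,
$$(1-\epsilon)\binom wj\le\sum_{i\in J(m)}\binom{w-m}{j-i}\binom mi\le\binom wj .$$
This gives (b), since $(1-2\epsilon)(1-\epsilon)\ge1-3\epsilon$. Every terminal has $|e|\ge3$, and with the bound on the number of ports this gives (c). Finally, a $j$-set that contains $z$ and misses $T$ has the form $z\cup S$ with $S\subset V$ and $j-|S|=1$. The fiber over such an $S$ is the cone with apex $z$, which gives (a).
\end{proof}

\subsection{Moving a terminal}

In Proposition \ref{top} the ports must have the form $G\cup S$, and the tree must contain prescribed faces. We now show that these restrictions only double the number of terminals. We use the basic theory of binary matroids \cite{oxley}, identifying sets with their indicator vectors. Recall that lying in a common circuit is a transitive relation on distinct elements, that it defines the components, and that a matroid and its dual have the same components. The next observation goes back to Lehman \cite{lehman}.

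\begin{claim}\label{lehman}
Let $C$ be a circuit of a binary matroid, and let $e\notin C$ lie in the same component as $C$. Then $C=C_1+C_2$ for two circuits that contain $e$.
\end{claim}

\begin{proof}
Among the circuits that contain $e$ and meet $C$, choose $C_1$ with $C_1\setminus C$ minimal. The cycle $C+C_1$ is a disjoint union of circuits. Let $C_2$ be the one that contains $e$. It meets $C$, since otherwise it would be a proper subset of $C_1$. By minimality $C_2\setminus C=C_1\setminus C$. Thus $C_1+C_2$ is a cycle contained in $C$. It is nonzero because $C_2$ misses $C\cap C_1$, and so it equals $C$.
\end{proof}

\begin{claim}\label{move}
Let $T\subset W$ and $3\le j\le|W|-2$, and let $\sigma\subset W$ be a $j$-set with $|\sigma\cap T|\ge2$. Let $E'\cup\{e\}$, where $e\notin E'$, be an independent family of $i$-subsets of $W\setminus T$.

(i) If $i=j-1$, then $\partial\sigma=\gamma^1+\gamma^2$, where each $\gamma^u$ has a source $(L^u,e)$ with $E'\subset L^u$.

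(ii) If $i=j+1$, then $\sigma^*=\psi^1+\psi^2$, where each $\psi^u$ has a sink $(L^u,e)$ with $E'\subset L^u$.
\end{claim}

\begin{proof}
Consider the matroid on the $i$-subsets of $W$ that is represented by their boundaries in $Z_{i-1}(W)/\spn{E'}$. We first show that $e$ and all $i$-sets that meet $T$ lie in one component.

Let $\omega$ be an $(i+1)$-set that meets $T$. Its facets form a cycle of the matroid, which we split into disjoint circuits. The boundary of any of these circuits is in $\spn{E'}$, so it involves no set that meets $T$. Hence $\omega\setminus x$ and $\omega\setminus y$ lie in the same circuit whenever $\omega\setminus\{x,y\}$ meets $T$. If $|\omega\cap T|=1$, this applies to all pairs of facets that meet $T$. If $|\omega\cap T|\ge2$, it applies to all pairs of the $i+1\ge3$ facets, with at most one exception. In both cases the facets that meet $T$ lie in a single circuit.

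Since $i\ge2$, any two $i$-sets that meet $T$ are connected by a sequence of one-point exchanges through such sets. They therefore lie in one component. Now take $\omega=e\cup x$ with $x\in T$. All its facets other than $e$ meet $T$, and $e$ is not a loop. So $e$ lies in the circuit that contains the other facets, and hence in the same component.

(i) By the above, the facets of $\sigma$ form a circuit in the component of $e$. Write it as $C_1+C_2$, as in Claim \ref{lehman}. The family $E'\cup(C_u\setminus\{e\})$ is independent, and we extend it to a tree $L^u$. Then $e\notin L^u$, and $\gamma^u=e+f_{L^u}(\partial e)$ is the sum of $C_u$ and a chain on $E'$. So $\gamma^1+\gamma^2+\partial\sigma$ is a cycle supported on $E'$, and is therefore zero.

(ii) For a functional $\psi$ on $Z_j(W)/\spn{E'}$, let its support be the family of $i$-sets $F$ with $\psi(\partial F)=1$. The cocircuits are the minimal nonempty supports. The functional $\sigma^*$ vanishes on $\spn{E'}$, and its support is $C=\{\sigma\cup x:x\notin\sigma\}$. If the support of $\psi$ is contained in $C$, then $\psi(\partial(\sigma\cup x))=\psi(\partial(\sigma\cup y))$ for all $x,y\notin\sigma$, because $\partial\partial(\sigma\cup x\cup y)=0$. So $C$ is a cocircuit, and it lies in the component of $e$.

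Applying Claim \ref{lehman} to the dual matroid, we write $\sigma^*=\psi^1+\psi^2$ on $Z_j(W)$, where $\psi^u$ vanishes on $\spn{E'}$ and its support is a cocircuit that contains $e$. The complement of a cocircuit is a hyperplane, so $\ker\psi^u$ is spanned by boundaries of $i$-sets. Extend $E'$ to a family whose boundaries form a basis of $\ker\psi^u$, and add $e$. The result is a tree $L^u$ with $e^*\circ f_{L^u}=\psi^u$. Finally, extend $\psi^1$ to $C_j(W)$ arbitrarily, and extend $\psi^2$ as $\sigma^*+\psi^1$.
\end{proof}

\section{The Number of Homotopy Types}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound follows from Kleitman's theorem. For the lower bound, fix $0<\epsilon<\frac15$ and let $n\to\infty$ through integers of one parity.

\medskip\noindent{\it The vertex set.}
Let $q=\lceil16/\epsilon\rceil$ and $c=2q$. Take $T$ from Corollary \ref{sparse}, and take $U,z,k,D,G$ from Proposition \ref{top}, with $|T|+|U|\equiv n\pmod2$. Let
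$$B=\{c,2c,4c,\ldots,2^{|B|-1}c\},\qquad W=T\sqcup U\sqcup B,\qquad w=|W|,$$
where $|B|$ is large in terms of all the previous choices, but does not depend on $n$. In particular, we assume that $2^{-w}\sum_{j\in J(w)}\binom wj>1-\epsilon$, and that Corollary \ref{sparse} provides $\cK_j$ and $\Pi_j$ for all $j\in J(w)$.

Put $p=2s=n-|T|-|U|$ and $r=s+k$. For large $n$ we regard $B$ as a subset of $\Z_p$, and we let $V=\Z_p\setminus B$. Then $W\sqcup V=T\sqcup U\sqcup\Z_p$ has $n$ points.

\medskip\noindent{\it The terminals.}
Let $j\in J(w)$. To each set that occurs as a first entry in $\Pi_j$ assign a set $F\subset B$ with $|F|+k=j-1$. To each set that occurs as a second entry assign a set $F\subset B$ with $|F|+k=j+1$. We can do this so that all the assigned sets, over all $j$ and both roles, are distinct. Indeed, a given size of $F$ arises from at most two values of $j$, and by Corollary \ref{sparse}(c) each of them requires at most $\frac Cw\binom wj$ sets. On the other hand, by (\ref{ratio}) the number of subsets of $B$ of that size is $(2^{-|T|-|U|}+o(1))\binom wj$ as $w\to\infty$.

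For an assigned set $F$, let $E_F$ be the family of all sets $F'\cup F''$ of size $|F|+k$, with $F'\subset U$ and $F''\subset B$, such that
$$(F''\ne F\text{ and }z\in F')\quad\text{or}\quad(F''=F\text{ and }F'\in D).$$
By Claim \ref{product}(i), $E_F\cup\{G\cup F\}$ is a tree on $U\cup B$. Apply Claim \ref{move} with $E'=E_F$ and $e=G\cup F$. If $F$ was assigned to a first entry $\sigma$, we get $\partial\sigma=\gamma^1_\sigma+\gamma^2_\sigma$ and two sources. If it was assigned to a second entry $\tau$, we get $\tau^*=\psi^1_\tau+\psi^2_\tau$ and two sinks.

List each of these two terminals $q$ times, and give the resulting $c$ entries the integers $\Sigma F-d$, where $0\le d<c$. The sums $\Sigma F$, computed in $\Z$, are distinct multiples of $c$, so all the integers in the list are distinct. Let
$$\Pi'_j=\{(\gamma^u_\sigma,\psi^v_\tau):(\sigma,\tau)\in\Pi_j,\ u,v\in\{1,2\}\}.$$
The value of $(\sigma,\tau)$ is the sum of the values of its four probes. Hence
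$$|\Pi_j'|\le4\binom wj,\qquad I(\cK_j,\Pi'_j)\ge(1-3\epsilon)\binom wj .$$

None of these data depends on $n$. For large $n$, Proposition \ref{read} therefore gives $a\in\Z_p$ and $\Pi\subset\In\times\Out$ such that
\begin{equation}\label{final}
I(\cK(a),\Pi)\ge(1-4\epsilon)\sum_{j\in J(w)}\binom{n-w}{r-j}\binom wj\ge(1-5\epsilon)\binom nr ,
\end{equation}
where the last step uses (\ref{ratio}).

\medskip\noindent{\it The complexes.}
We check that Proposition \ref{top} applies to every $K\in\cK(a)$. A port has the form $G\cup F\cup S$, where $|F\cup S|=r-k=s$ and $\Sigma(F\cup S)=a+d$ for some $0\le d<c$. So the ports are the sets $G\cup S'$, with $S'$ ranging over a family $P\subset X_{[a,\,a+c-1]}$ that does not depend on $K$. We already know that $K$ contains $\Out$ and is disjoint from $\In$.

It remains to show that $K$ contains the family $E$ of (\ref{defE}). Let $F'\cup F''\cup S\in E$, where $F'\subset U$, $F''\subset B$ and $S\subset V$. If $S$ is unreserved, then $F''\cup S\notin P$, and so $z\in F'$. The fiber $K_S$ is either a cone with apex $z$ or a member of some $\cK_j$, and in both cases it contains $F'\cup F''$, by Corollary \ref{sparse}(a). If $S$ is reserved for a terminal that belongs to the assigned set $F$, then $F''\cup S\in P$ iff $F''=F$. Hence $F'\cup F''\in E_F\subset K_S$.

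By Proposition \ref{top} and (\ref{final}), the modules $H^*(\Gamma_K)$ with $K\in\cK(a)$ fall into at least $2^{(1-5\epsilon)\binom nr}$ isomorphism classes. Since $r-n/2$ does not depend on $n$, we have $\binom nr=(1-o(1))\binom n{\lfloor n/2\rfloor}$. As $\epsilon$ was arbitrary, the theorem follows.
\end{proof}

\section{Concluding Remarks}\label{s:rem}

The Steenrod squares commute with suspension, so Theorem \ref{main} also holds for stable homotopy types. For fixed $\epsilon$, the complexes $\Gamma_K$ are $(n/2-O(1))$-connected and have dimension $n/2+O(1)$.

Our proof gives a very slow rate of convergence, and the true size of the error term remains open. It also does not show that integral homology alone takes $2^{(1-o(1))\binom n{\lfloor n/2\rfloor}}$ values. In particular, we have not addressed the conjecture in \cite{newman} on realizing every finite abelian group as torsion with few vertices, which was proposed there as a route to $\log_2\log_2h(n)\sim n$. That consequence now holds in the sharper form
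$$\log_2\log_2h(n)=n-\tfrac12\log_2(\pi n/2)+o(1).$$
Finally, one may ask whether the homotopy type of a uniformly random complex on $n$ vertices has entropy $(1-o(1))\binom n{\lfloor n/2\rfloor}$.

\end{document}
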